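\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[sc]{mathpazo}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\ba}{\mathbf a}
\newcommand{\I}{\mathtt I}
\newcommand{\CSP}{\mathrm{CSP}}
\newcommand{\IMP}{\mathrm{IMP}}
\newcommand{\Sol}{\mathsf{Sol}}
\newcommand{\End}{\mathsf{End}}
\newcommand{\pr}{\mathrm{pr}}
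\newcommand{\id}{\mathrm{id}}
\newcommand{\coNP}{\textbf{coNP}}
\newcommand{\NP}{\textbf{NP}}
\let\Gm=\Gamma
\let\Dl=\Delta
\let\vf=\varphi
\let\sse=\subseteq

\title{A Dichotomy for CSP-based Ideal Membership Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a constraint language $\Gm$ on a finite set $D$, the problem $\IMP_d(\Gm)$ asks whether a polynomial of degree at most $d$ lies in the ideal of an instance of $\CSP(\Gm)$. Its complexity has been classified for $|D|=2$. On larger domains it is known to be tractable for a few specific polymorphisms. We give a complete classification. If $\Gm$ has a Taylor polymorphism, then $\IMP_d(\Gm)$ is solvable in polynomial time for every $d$. This confirms a suggestion of Bulatov and Rafiey [STOC'22]. The running time is $2^{O(d)}$ times a fixed polynomial, and truncated Gr\"obner bases can also be computed efficiently. For every other $\Gm$ we determine the exact degree at which the problem changes from polynomial time to \coNP-complete. This degree is at most $\binom{|D|}2$, and the bound is attained.

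The key step is to show that, in the presence of a Taylor polymorphism, every rational linear dependency between functions of the coordinates of a relation is a sum of dependencies between two coordinates. As a further application we determine all $\Gm$ and $d$ for which ideal membership has Polynomial Calculus proofs of bounded degree. Such proofs exist for every $d$ if and only if $\Gm$ with constants has bounded width.
\end{abstract}

\section{Introduction}

\paragraph{The Ideal Membership Problem.}
The input of the Ideal Membership Problem (IMP) consists of polynomials $f,f_1,\dots,f_s$, and the question is whether $f=q_1f_1+\dots+q_sf_s$ for some polynomials $q_i$. When the $f_i$ describe the feasible solutions of a combinatorial problem, this amounts to asking whether the identity $f=0$ holds for all feasible solutions. Knowing the low degree identities is what one needs in order to set up theta body relaxations. It is also the main hypothesis in the criterion of Raghavendra and Weitz \cite{RW17} for Sum-of-Squares (SOS) proofs to have small coefficients, an issue raised by O'Donnell \cite{OD17}.

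\paragraph{IMP and CSP.}
Let $\Gm$ be a constraint language, that is, a finite set of relations on a finite set $D\subset\Q$. Each instance $\cP$ of the Constraint Satisfaction Problem $\CSP(\Gm)$ has an ideal $\I(\cP)$, which consists of the polynomials vanishing on all solutions of $\cP$. The problem $\IMP(\Gm)$ is to decide, given $f$ and $\cP$, whether $f\in\I(\cP)$. Its restriction to polynomials of degree at most $d$ is $\IMP_d(\Gm)$. The complexity of $\IMP_0(\Gm)$, which is the complement of $\CSP(\Gm)$, is given by the dichotomy theorem of Bulatov \cite{Bul17} and Zhuk \cite{Zhuk20}. Mastrolilli \cite{Mas19} began the study of higher degrees, and Bulatov and Rafiey \cite{BR20} posed the following question.

\begin{problem}\label{prob:main}
Classify the constraint languages $\Gm$ for which $\IMP_d(\Gm)$ has a polynomial time algorithm.
\end{problem}

Let $\Gm^*$ be $\Gm$ together with all the constant relations $\{a\}$, $a\in D$. We call $\Gm$ \emph{Taylor} if it has an idempotent Taylor polymorphism. This is the condition under which $\CSP(\Gm^*)$ is tractable. It is shown in \cite{BR20} that for all other languages $\IMP_{|D|(|D|-1)}(\Gm)$ is \coNP-complete, and it is suggested there that every Taylor language may be tractable in every degree.

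\paragraph{Known tractable cases.}
The Boolean case was settled by Mastrolilli \cite{Mas19} and by Bharathi and Mastrolilli \cite{BhM21}, except for one case in degree~1, which was recently completed by Bortolotti and Mastrolilli \cite{BM26}. For larger domains the main theorem of \cite{BR20} gives tractability for semilattice polymorphisms, for the dual discriminator (see also \cite{BhM21}), and for the affine operation of $\Z_p$. The last case was extended to all finite Abelian groups in \cite{BR22}. The most recent additions \cite{BM26} are the median of a chain and the fixed-value majority operations on three elements. These results rely on an explicit description of the invariant relations, or on a reduction to a case where one is available. To our knowledge Problem~\ref{prob:main} has been open even for general majority polymorphisms and for general Mal'tsev polymorphisms.

\paragraph{Proofs of membership.}
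One may also ask for a bounded degree derivation of $f$ from the constraints of $\cP$ in Polynomial Calculus (PC). Bortolotti, Mastrolilli and Vargas \cite{BMV25} showed that such derivations yield bounds on the coefficients of SOS proofs, and constructed them for semilattice and dual discriminator polymorphisms. The paper \cite{BM26} adds the majority operations just mentioned and classifies the Boolean languages. For $d=0$ such derivations exist precisely for languages of bounded width, by a theorem of Atserias and Ochremiak \cite{AO19}.

\subsubsection*{Our contribution}

Throughout, $N$ is the size of the input, and hidden constants depend only on $\Gm$.

\paragraph{Tractability.}
Our main result is that the necessary condition from \cite{BR20} is sufficient.

\begin{theorem}\label{thm:main}
If $\Gm$ is Taylor, then $\IMP_d(\Gm)$ can be solved in time $2^{O(d)}N^{O(1)}$.
\end{theorem}

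This covers all the polymorphisms listed above, as well as arbitrary majority, near-unanimity and Mal'tsev operations. The exponent of $N$ does not depend on $d$, so the algorithm remains polynomial for $d=O(\log N)$. Some restriction on the degree is necessary (Example~\ref{ex:unbounded}).

\paragraph{A dichotomy in every degree.}
A language that is not Taylor may still be tractable in small degrees, as observed in \cite{BR20}. We determine exactly when this happens. The threshold $\tau(\Gm)$ below is defined in terms of the endomorphisms of $\Gm$ in Section~\ref{sec:threshold}.

\begin{theorem}\label{thm:dichotomy}
For every $\Gm$ there is a number $\tau(\Gm)\in\{0,1,2,\dots\}\cup\{\infty\}$, computable from $\Gm$, such that $\IMP_d(\Gm)$ is solvable in polynomial time if $d<\tau(\Gm)$ and is \coNP-complete if $d\ge\tau(\Gm)$. If $\Gm$ is Taylor then $\tau(\Gm)=\infty$. Otherwise $\tau(\Gm)\le\binom{|D|}2$, and this bound is attained on every $D$ with $|D|\ge3$.
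\end{theorem}

\paragraph{Gr\"obner bases.}
In every tractable case the low degree part of the ideal has a local description, and it can be computed.

\begin{theorem}\label{thm:GB}
Let $d<\tau(\Gm)$ and let $\cP$ be an instance of $\CSP(\Gm)$.
\begin{itemize}
\item[(1)] Every $f\in\I(\cP)$ of degree at most $d$ is a sum of members of $\I(\cP)$, each of which involves at most $2d$ variables.
\item[(2)] For fixed $d$, the $d$-truncated reduced Gr\"obner basis of $\I(\cP)$ in the graded lexicographic order can be computed in polynomial time. So can a representation of any $f$ as in (1) in terms of this basis.
\end{itemize}
\end{theorem}

\paragraph{Polynomial Calculus.}
The existence of bounded degree derivations is governed by a second threshold.

\begin{theorem}\label{thm:PC}
For every $\Gm$ there is $\omega(\Gm)\le\tau(\Gm)$ with the following properties.
\begin{itemize}
\item[(1)] If $d<\omega(\Gm)$, then every $f\in\I(\cP)$ of degree at most $d$ has a PC derivation from $\cP$ of degree $2d(|D|-1)+O(1)$, which can be found in time $2^{O(d)}N^{O(1)}$.
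\item[(2)] If $d\ge\omega(\Gm)$, then no constant bounds the degree of PC derivations needed for such $f$.
\end{itemize}
If $\Gm^*$ has bounded width then $\omega(\Gm)=\infty$. Otherwise $\omega(\Gm)\le\binom{|D|}2$.
\end{theorem}

In particular, the SOS coefficient bounds of \cite{BMV25,BM26} hold whenever $\Gm^*$ has bounded width (Corollary~\ref{cor:SOS}).

\paragraph{The method.}
Encode each entry of a tuple by a unit vector, and consider the linear span of the encoded tuples of a relation. We prove in Section~\ref{sec:linear} that for Taylor languages this span is determined by the binary projections of the relation, although the relation itself need not be. The span is closed under the multilinear extensions of polymorphisms. By a theorem of Barto and Kozik \cite{BK12} there are cyclic polymorphisms of every large prime arity $p$. The extension of such a polymorphism returns $0$ if any argument is $0$, and it is idempotent modulo $p$. These two properties suffice for an induction in the style of Baker and Pixley \cite{BP75}. Deciding membership then takes only calls to a CSP algorithm and Gaussian elimination.

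The action of polymorphisms on probability distributions, which is the nonnegative case of the multilinear extension, was studied by Kun and Szegedy \cite{KS09}. It was also used by Brown-Cohen and Raghavendra \cite{BCR15}, who proved a correlation decay theorem for cyclic operations. We use signed vectors, and divisibility takes the place of their analytic estimates.

\section{Preliminaries}

\subsection{The ideal of a CSP instance}

We write $[m]=\{1,\dots,m\}$ and $t=|D|$, and assume $t\ge2$. An instance $\cP$ of $\CSP(\Gm)$ has a set $X$ of variables and a set of constraints $R(x_1,\dots,x_r)$ with $R\in\Gm$ and $x_i\in X$. Its set of solutions is $\Sol(\cP)\sse D^X$. A \emph{partial assignment} is a map $\alpha:S\to D$ with $S\sse X$. It is \emph{extendable} if it is the restriction of a solution.

The \emph{domain polynomial} of $x$ is $f_D(x)=\prod_{a\in D}(x-a)$. Let $\delta_a$ be the univariate polynomial of degree $t-1$ that equals $1$ at $a$ and $0$ on the rest of $D$. Then $\sum_{a\in D}\delta_a=1$. For $\alpha:S\to D$ put
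\[
\chi_\alpha=\prod_{x\in S}\delta_{\alpha(x)}(x).
\]
The \emph{axioms} of $\cP$ are the domain polynomials, together with the polynomials $\chi_\alpha$, where $\alpha$ is an assignment to the variables of a constraint that violates this constraint. They generate the ideal $\I(\cP)\sse\Q[X]$. Other standard ways to encode the constraints give the same ideal, and change the degrees of derivations by at most a constant \cite{BM26}.

\begin{lemma}\label{lem:grid}
Let $g\in\Q[X]$.
\begin{itemize}
\item[(1)] If $g$ vanishes on $D^X$, then $g=\sum_{x\in X}q_xf_D(x)$ with $\deg(q_xf_D(x))\le\deg g$, and each $q_x$ is a sum of monomials dividing monomials of $g$, with rational coefficients.
\item[(2)] If $g$ is nonzero at exactly one point of $D^X$, then $\deg g\ge|X|(t-1)$.
\item[(3)] $g\in\I(\cP)$ if and only if $g$ vanishes on $\Sol(\cP)$.
\end{itemize}
\end{lemma}

\begin{proof}
Divide $g$ by the domain polynomials. The remainder has total degree at most $\deg g$, has degree less than $t$ in each variable, and agrees with $g$ on $D^X$. By uniqueness of interpolation it equals $\sum_{\vf\in D^X}g(\vf)\chi_\vf$. This gives (1) and (2). For (3), note that the axioms vanish on solutions, and that $\chi_\vf$ is a multiple of an axiom whenever $\vf\notin\Sol(\cP)$.
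\end{proof}

By (3), it makes no difference if membership is considered over $\mathbb R$ or $\mathbb C$. Input polynomials are lists of monomials with rational coefficients and with exponents in unary. By (3) again, $\IMP(\Gm)$ is in \coNP.

\subsection{Polymorphisms}

An operation $c:D^p\to D$ is a \emph{polymorphism} of $\Gm$ if applying it coordinatewise to any $p$ tuples of a relation $R\in\Gm$ gives a tuple of $R$. It then also preserves $\Sol(\cP)$ for every instance $\cP$. The operation is \emph{idempotent} if $c(a,\dots,a)=a$ for all $a$. It is \emph{cyclic} if $p\ge2$ and $c(a_1,a_2,\dots,a_p)=c(a_2,\dots,a_p,a_1)$ for all $a_1,\dots,a_p$. The following theorem may be taken as the definition of a Taylor language.

\begin{theorem}[{\cite[Theorem 4.1]{BK12}}]\label{thm:cyclic}
For a language $\Dl$ on a finite set $E$ the following are equivalent: $\Dl$ is Taylor; $\Dl$ has an idempotent cyclic polymorphism; $\Dl$ has an idempotent cyclic polymorphism of arity $p$ for every prime $p>|E|$.
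\end{theorem}

\begin{theorem}[\cite{Bul17,Zhuk20}; hardness from \cite{BJK05}]\label{thm:CSP}
If $\Dl$ is Taylor, then $\CSP(\Dl^*)$ is solvable in polynomial time. Otherwise $\CSP(\Dl^*)$ is \NP-complete.
\end{theorem}

A constraint with a constant relation $\{a\}$ is said to \emph{pin} its variable to $a$.

\subsection{Polynomial Calculus and bounded width}\label{sec:width}

A \emph{PC derivation} of $f$ from a set of axioms is a sequence of polynomials ending in $f$. Each of them is an axiom, a linear combination of two earlier ones, or an earlier one multiplied by a variable. The \emph{degree} of the derivation is the largest degree of a polynomial in it. A \emph{refutation} is a derivation of $1$. Once $g$ has been derived, any multiple $qg$ can be derived by further steps of degree at most $\deg(qg)$.

Let $\Dl$ be a language on $E$, let $k$ be at least the arity of every relation in $\Dl$, and let $\cQ$ be an instance of $\CSP(\Dl)$. The \emph{$k$-refuted} assignments of $\cQ$ are generated by the following rules. A partial assignment $\alpha:S\to E$ with $|S|\le k$ is $k$-refuted if
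\begin{itemize}
\item[(R1)] $\alpha$ violates a constraint whose variables lie in $S$, or
\item[(R2)] a restriction of $\alpha$ is $k$-refuted, or
\item[(R3)] $|S|<k$ and for some $y\notin S$ all extensions of $\alpha$ to $S\cup\{y\}$ are $k$-refuted.
\end{itemize}
The language $\Dl$ has \emph{bounded width} if there is $k$ such that the empty assignment is $k$-refuted in every unsatisfiable instance \cite{FV98}. If $\Dl$ has a near-unanimity or a semilattice polymorphism, then $\Dl^*$ has bounded width. If $\Dl^*$ has bounded width, then $\Dl$ is Taylor \cite{LZ07}. See \cite{BK14} for the full characterization.

The \emph{Boolean encoding} of $\cQ$ has an indeterminate $y_{x,b}$ for every variable $x$ and every $b\in E$. The axioms of a variable $x$ are $y_{x,b}^2-y_{x,b}$, $\prod_{b\in E}(1-y_{x,b})$, and $y_{x,b}y_{x,b'}$ for $b\ne b'$. The axioms of a constraint $R(x_1,\dots,x_r)$ are the products $\prod_iy_{x_i,b_i}$ with $(b_1,\dots,b_r)\in E^r\setminus R$. We need the following consequence of the gap theorem of Atserias and Ochremiak.

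\begin{theorem}[\cite{AO19}]\label{thm:AO}
If $\Dl$ does not have bounded width, then for every $K$ there is an unsatisfiable instance of $\CSP(\Dl)$ whose Boolean encoding has no PC refutation over $\mathbb R$ of degree at most $K$.
\end{theorem}

\section{Linear dependencies and cyclic polymorphisms}\label{sec:linear}

In this section we prove the structural result on which the rest of the paper depends. For a finite set $A$, let $e_a$, $a\in A$, be the standard basis of $\Q^A$. Let $R\sse A_1\times\dots\times A_m$ be a relation on finite sets. For $\ba=(a_1,\dots,a_m)$ put $e(\ba)=(e_{a_1},\dots,e_{a_m})$, and define
\[
L(R)=\mathrm{span}\{e(\ba)\mid\ba\in R\}\sse\Q^{A_1}\oplus\dots\oplus\Q^{A_m}.
\]
Elements of the direct sum are written $v=(v_1,\dots,v_m)$ with $v_i\in\Q^{A_i}$. For $J\sse[m]$ let $\pr_J$ denote projection onto the coordinates in $J$. Since projection is linear,
\begin{equation}\label{eq:proj}
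\pr_JL(R)=L(\pr_JR).
\end{equation}

\begin{definition}
The relation $R$ is \emph{Taylor} if for infinitely many primes $p$ there are $p$-ary idempotent cyclic operations $c_1,\dots,c_m$ on $A_1,\dots,A_m$ that \emph{preserve} $R$. This means that for all $\ba^1,\dots,\ba^p\in R$ the tuple with $i$-th entry $c_i(a^1_i,\dots,a^p_i)$ is in $R$.
\end{definition}

Projections of Taylor relations are Taylor.

\subsection{Multilinear extensions}

An operation $c:A^p\to A$ extends to the multilinear operation on $\Q^A$ given by
\[
\hat c(u^1,\dots,u^p)=\sum_{(a_1,\dots,a_p)\in A^p}u^1(a_1)\cdots u^p(a_p)\,e_{c(a_1,\dots,a_p)}.
\]
Note that $\hat c$ returns $0$ as soon as one of its arguments is $0$.

\begin{lemma}\label{lem:closed}
Suppose that $p$-ary operations $c_1,\dots,c_m$ preserve $R$, and let $w^1,\dots,w^p\in L(R)$. Then the vector whose $i$-th component is $\hat c_i(w^1_i,\dots,w^p_i)$, $i\in[m]$, belongs to $L(R)$.
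\end{lemma}

\begin{proof}
This vector depends multilinearly on $w^1,\dots,w^p$, so we may assume that $w^s=e(\ba^s)$ with $\ba^s\in R$ for all $s\in[p]$. It then equals $e(\ba)$, where $a_i=c_i(a^1_i,\dots,a^p_i)$, and $\ba\in R$.
\end{proof}

\begin{lemma}\label{lem:frobenius}
Let $c$ be an idempotent cyclic operation on $A$ of prime arity $p$. Then for every $u\in\Z^A$,
\[
\hat c(u,\dots,u)\equiv u\pmod p.
\]
\end{lemma}

\begin{proof}
The summand $u(a_1)\cdots u(a_p)\,e_{c(a_1,\dots,a_p)}$ is unchanged by a cyclic shift of $(a_1,\dots,a_p)$. As $p$ is prime, the orbit of a nonconstant tuple under cyclic shifts has exactly $p$ elements, and so it contributes $0$ modulo $p$. By idempotence the constant tuples contribute $\sum_au(a)^pe_a$. This is congruent to $u$ by Fermat's little theorem.
\end{proof}

\subsection{Binary projections determine the span}

\begin{theorem}\label{thm:span}
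Let $R\sse A_1\times\dots\times A_m$ be a Taylor relation, $m\ge2$. Then $v\in L(R)$ if and only if
\begin{equation}\label{eq:pairs}
(v_i,v_j)\in L(\pr_{i,j}R)\qquad\text{for all } 1\le i<j\le m.
\end{equation}
\end{theorem}

\begin{proof}
Necessity follows from \eqref{eq:proj}. We prove sufficiency by induction on $m$, the case $m=2$ being trivial. Let $m\ge3$ and let $v$ satisfy \eqref{eq:pairs}. By the induction hypothesis for $\pr_{2,\dots,m}R$ and by \eqref{eq:proj}, some vector of $L(R)$ agrees with $v$ in the components $2,\dots,m$. Subtracting it from $v$ affects neither \eqref{eq:pairs} nor membership in $L(R)$. The same holds for multiplication by a positive integer. We may therefore assume that $v=(u,0,\dots,0)$ with $u\in\Z^{A_1}$. We have to show that $u$ lies in the subspace
\[
U=\{u'\in\Q^{A_1}\mid(u',0,\dots,0)\in L(R)\}.
\]

Suppose it does not. Then there is a linear form $\ell$ on $\Q^{A_1}$ with integer coefficients that vanishes on $U$ and has $\ell(u)\neq0$. Choose a prime $p>\max\{m,|\ell(u)|\}$ for which $R$ is preserved by $p$-ary idempotent cyclic operations $c_1,\dots,c_m$.

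For each $j\in\{2,\dots,m\}$ we have $(u,0)\in L(\pr_{1,j}R)$. By \eqref{eq:proj} there is $w^j\in L(R)$ with
\[
w^j_1=u,\qquad w^j_j=0.
\]
Apply Lemma~\ref{lem:closed} to the list $w^2,w^3,\dots,w^m,w^m,\dots,w^m$, in which $w^m$ is repeated so as to make the length $p$. The first component of the resulting vector is $\hat c_1(u,\dots,u)$. For $j\ge2$ its $j$-th component is $0$, because one of the arguments of $\hat c_j$ is $w^j_j=0$. Hence $\hat c_1(u,\dots,u)\in U$. Now Lemma~\ref{lem:frobenius} gives
\[
\ell(u)\equiv\ell(\hat c_1(u,\dots,u))=0\pmod p,
\]
which contradicts $0<|\ell(u)|<p$.
\end{proof}

The prime $p$ may be very large, but the operations $c_i$ occur only in the proof and are never computed. We will use the theorem in its dual form.

\begin{corollary}\label{cor:dual}
Let $R\sse A_1\times\dots\times A_m$ be a Taylor relation, $m\ge2$, and let $f_i:A_i\to\Q$ for $i\in[m]$. Then $\sum_if_i(a_i)=0$ for all $\ba\in R$ if and only if there are functions $g_{ij}:A_i\to\Q$, $i\ne j$, such that
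\[
f_i=\sum_{j\ne i}g_{ij}\quad\text{for all }i,\qquad g_{ij}(a)+g_{ji}(b)=0\quad\text{for all } i<j \text{ and }(a,b)\in\pr_{i,j}R.
\]
\end{corollary}

\begin{proof}
With respect to the standard inner product, the first condition says that $(f_1,\dots,f_m)\in L(R)^\perp$. Let $L_{ij}=\{v\mid(v_i,v_j)\in L(\pr_{i,j}R)\}$. By Theorem~\ref{thm:span} we have $L(R)=\bigcap_{i<j}L_{ij}$, and so $L(R)^\perp=\sum_{i<j}L_{ij}^\perp$. A vector belongs to $L_{ij}^\perp$ exactly when its components other than the $i$-th and the $j$-th are zero, and these two components $g_{ij},g_{ji}$ satisfy $g_{ij}(a)+g_{ji}(b)=0$ on $\pr_{i,j}R$.
\end{proof}

\begin{example}
The Taylor condition cannot be dropped. Let $R=\{(1,0,0),(0,1,0),(0,0,1)\}$. The vector $(e_0,e_0,e_0)$ satisfies \eqref{eq:pairs}. It is not in $L(R)$, because every $v\in L(R)$ satisfies $v_1(1)+v_2(1)+v_3(1)=v_1(0)+v_1(1)$.
\end{example}

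\section{Tractability of Taylor languages}\label{sec:taylor}

To pass from Corollary~\ref{cor:dual} to polynomials, we treat the set of variables of each monomial as a single coordinate.

Let $\Dl$ be a Taylor language on a finite set $E\subset\Q$, let $\cQ$ be an instance of $\CSP(\Dl)$ on variables $X$, and let $f\in\Q[X]$ have degree at most $d$. Grouping the monomials of $f$ by the variables they contain, write
\[
f=f_1+\dots+f_m,\qquad f_i\in\Q[S_i],\quad S_i\sse X,\quad|S_i|\le d.
\]
Adding zero summands if necessary, we assume that $m\ge2$. Consider the following system of linear equations in the unknowns $g_{ij}(\alpha)$, where $i\ne j$ and $\alpha\in E^{S_i}$:
\begin{align}
\sum_{j\ne i}g_{ij}(\alpha)&=f_i(\alpha)&&\text{for } i\in[m],\ \alpha\in E^{S_i},\label{eq:sys1}\\
g_{ij}(\gamma|_{S_i})+g_{ji}(\gamma|_{S_j})&=0&&\text{for } i<j \text{ and extendable }\gamma\in E^{S_i\cup S_j}.\label{eq:sys2}
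\end{align}

\begin{proposition}\label{pro:system}
\begin{itemize}
\item[(1)] The polynomial $f$ vanishes on $\Sol(\cQ)$ if and only if the system \eqref{eq:sys1}--\eqref{eq:sys2} has a solution.
\item[(2)] The system can be constructed and solved in time $2^{O(d)}N^{O(1)}$.
\item[(3)] If it has a solution, then within the same time one can find a list of non-extendable partial assignments $\gamma$, each on at most $2d$ variables, and numbers $\mu_\gamma\in\Q$ such that
\begin{equation}\label{eq:local}
f(\psi)=\sum_{\gamma\,:\,\psi\text{ extends }\gamma}\mu_\gamma\qquad\text{for all }\psi\in E^X.
\end{equation}
\end{itemize}
\end{proposition}

\begin{proof}
(1) Let $A_i=E^{S_i}$ and
\[
R=\{(\psi|_{S_1},\dots,\psi|_{S_m})\mid\psi\in\Sol(\cQ)\}\sse A_1\times\dots\times A_m.
\]
By Theorem~\ref{thm:cyclic}, for every prime $p>|E|$ the language $\Dl$ has a $p$-ary idempotent cyclic polymorphism $c$. Acting pointwise, $c$ induces an idempotent cyclic operation on each $A_i$. These operations preserve $R$, because $c$ preserves $\Sol(\cQ)$. Thus $R$ is a Taylor relation. Moreover, $\pr_{i,j}R$ consists of the pairs $(\gamma|_{S_i},\gamma|_{S_j})$ with $\gamma\in E^{S_i\cup S_j}$ extendable. Now apply Corollary~\ref{cor:dual}.

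(2) There are at most $m^2|E|^{2d}$ assignments $\gamma$ to consider, and $m=O(N)$. To test whether $\gamma$ is extendable, pin the variables of $S_i\cup S_j$ according to $\gamma$. This gives an instance of $\CSP(\Dl^*)$, which is solved in polynomial time by Theorem~\ref{thm:CSP}. The numbers $f_i(\alpha)$ have polynomial bit size, and the other coefficients are $0$ and $1$. So Gaussian elimination takes time $2^{O(d)}N^{O(1)}$.

(3) By \eqref{eq:sys1}, for every $\psi\in E^X$,
\[
f(\psi)=\sum_{i<j}\bigl(g_{ij}(\psi|_{S_i})+g_{ji}(\psi|_{S_j})\bigr).
\]
For each $i<j$ list all non-extendable $\gamma\in E^{S_i\cup S_j}$, with $\mu_\gamma=g_{ij}(\gamma|_{S_i})+g_{ji}(\gamma|_{S_j})$. The list may contain repetitions. Extendable assignments contribute nothing by \eqref{eq:sys2}, and \eqref{eq:local} follows.
\end{proof}

Theorem~\ref{thm:main} follows from parts (1) and (2), with $\Dl=\Gm$, and Lemma~\ref{lem:grid}(3).

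\begin{example}\label{ex:unbounded}
Without a bound on the degree, $\IMP(\Gm)$ can be \coNP-complete for a Taylor language. Let $D=\{0,1,2\}$ and $R=\{(1,1),(1,2),(2,1)\}$. This relation has the polymorphism $\min$. Take a graph on vertices $x_1,\dots,x_n$, none of them isolated, and impose $R$ on every edge. The solutions correspond to independent sets, whose vertices are those assigned the value $2$. For $s\le n$ the polynomial $\prod_{j=0}^{s-1}(x_1\cdots x_n-2^j)$ has $s+1$ monomials. It vanishes on all solutions if and only if there is no independent set of size $s$.
\end{example}

\section{A dichotomy in every degree}\label{sec:dichotomy}

We now consider arbitrary languages. The idea is that a polynomial of low degree may be unable to distinguish a solution from its images in the Taylor parts of $\Gm$.

\subsection{Retracts and thresholds}\label{sec:threshold}

Let $\End(\Gm)$ be the monoid of \emph{endomorphisms}, that is, unary polymorphisms, of $\Gm$. We write $gh$ for the composition $g\circ h$. A set $E\sse D$ is a \emph{retract} if $E=\rho(D)$ for some $\rho\in\End(\Gm)$ with $\rho\rho=\rho$. Such a $\rho$ is the identity on $E$. Let $\Gm_E$ be the language on $E$ obtained by restricting every relation of $\Gm$ to $E$. Restricting the constraints of an instance $\cP$ gives an instance $\cP_E$ of $\CSP(\Gm_E)$, with $\Sol(\cP_E)=\Sol(\cP)\cap E^X$. Define
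\begin{align*}
\cT&=\{h\in\End(\Gm)\mid h(D)\sse E\text{ for some retract $E$ such that $\Gm_E$ is Taylor}\},\\
\cB&=\{h\in\End(\Gm)\mid h(D)\sse E\text{ for some retract $E$ such that $(\Gm_E)^*$ has bounded width}\}.
\end{align*}
Then $\cB\sse\cT$. We identify a map $h:D\to D$ with the point $(h(a))_{a\in D}$, so that polynomials in the indeterminates $z_a$, $a\in D$, can be evaluated at $h$.

\begin{definition}
For $\cH\sse\End(\Gm)$, let $\theta(\cH)$ be the least degree of a polynomial $F\in\Q[z_a:a\in D]$ that vanishes on $\cH$ but not on all of $\End(\Gm)$. If there is no such polynomial, that is, if $\cH=\End(\Gm)$, let $\theta(\cH)=\infty$. We set
\[
\tau(\Gm)=\theta(\cT),\qquad\omega(\Gm)=\theta(\cB).
\]
\end{definition}

Clearly $\omega(\Gm)\le\tau(\Gm)$. The set $\cT$ can be computed by searching, for each retract $E$, for an idempotent cyclic polymorphism of $\Gm_E$ of one prime arity greater than $|E|$. Then $\tau(\Gm)$ is found by linear algebra.

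\begin{lemma}\label{lem:bound}
If $\Gm$ is Taylor then $\tau(\Gm)=\infty$, and otherwise $\tau(\Gm)\le\binom t2$. If $\Gm^*$ has bounded width then $\omega(\Gm)=\infty$, and otherwise $\omega(\Gm)\le\binom t2$.
\end{lemma}

\begin{proof}
The set $D$ is itself a retract, so $\cT=\End(\Gm)$ if $\Gm$ is Taylor. Otherwise no member of $\cT$ is injective. Then $\prod_{a<b}(z_a-z_b)$ vanishes on $\cT$ but not at the identity map. The argument for $\cB$ is the same.
\end{proof}

\subsection{Below the threshold}

\begin{lemma}\label{lem:average}
Let $\cH\sse\End(\Gm)$ with $\theta(\cH)>0$. There are numbers $\lambda_h\in\Q$, $h\in\cH$, such that for every finite $X$, every $f\in\Q[X]$ of degree less than $\theta(\cH)$, and every $\vf\in D^X$,
\[
f(\vf)=\sum_{h\in\cH}\lambda_hf(h\circ\vf).
\]
\end{lemma}

\begin{proof}
If $\theta(\cH)=\infty$, take $\lambda_{\id}=1$ and all other $\lambda_h=0$. Otherwise consider the finite dimensional space of polynomials in the $z_a$ of degree less than $\theta(\cH)$. A polynomial in this space that vanishes on $\cH$ also vanishes at $\id$. Hence evaluation at $\id$ is a linear combination of evaluations at the points of $\cH$. That is, $F(\id)=\sum_h\lambda_hF(h)$ for all $F$ in the space. Apply this to the polynomial $F$ obtained from $f$ by substituting $z_{\vf(x)}$ for each $x\in X$. It satisfies $F(h)=f(h\circ\vf)$ for every $h$.
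\end{proof}

\begin{proposition}\label{pro:easy}
Let $\deg f\le d<\tau(\Gm)$. Then $f\in\I(\cP)$ if and only if $f$ vanishes on $\Sol(\cP_E)$ for every retract $E$ such that $\Gm_E$ is Taylor. Consequently $\IMP_d(\Gm)$ is solvable in polynomial time.
\end{proposition}

\begin{proof}
Necessity holds because $\Sol(\cP_E)\sse\Sol(\cP)$. For sufficiency, let $\vf\in\Sol(\cP)$. For each $h\in\cT$ the map $h\circ\vf$ is a solution of $\cP_E$ for one of these retracts $E$, and so $f(h\circ\vf)=0$. By Lemma~\ref{lem:average}, $f(\vf)=0$. The number of retracts is a constant, and each of them is handled by Proposition~\ref{pro:system}.
\end{proof}

\subsection{At and above the threshold}

As usual \cite{BJK05}, we simulate constants by adding to the instance a copy of the language itself. As in \cite{BR20}, we let the input polynomial select the useful assignments to the added variables. The next lemma shows that this can be done in degree $\theta(\cH)$.

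\begin{lemma}\label{lem:selector}
Let $\cH\sse\End(\Gm)$ with $\theta(\cH)<\infty$. There are $h\in\End(\Gm)\setminus\cH$, a retract $E\supseteq h(D)$, and a polynomial $G\in\Q[z_a:a\in D]$ of degree at most $\theta(\cH)$ such that
\begin{itemize}
\item[(1)] $G(\id)\ne0$;
\item[(2)] for every $g\in\End(\Gm)$ with $G(g)\ne0$ there is $g'\in\End(\Gm)$ such that $g'(D)\sse E$ and $g'g$ is the identity on $E$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $F$ be a polynomial of degree $\theta(\cH)$ as in the definition of $\theta$. Among the endomorphisms $h$ with $F(h)\ne0$, choose one for which the set $\End(\Gm)h=\{gh\mid g\in\End(\Gm)\}$ is as small as possible. Then $h\notin\cH$. Let $E=\rho(D)$, with $\rho\rho=\rho$, be an inclusion-minimal retract containing $h(D)$. Let $G$ be obtained from $F$ by substituting $z_{h(a)}$ for each $z_a$. Then $G(g)=F(gh)$ for every $g$, which gives (1).

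Suppose that $G(g)\ne0$, that is, $F(gh)\ne0$. We have $\End(\Gm)gh\sse\End(\Gm)h$, and by the choice of $h$ these sets are equal. So $g_1gh=h$ for some $g_1\in\End(\Gm)$. The endomorphism $\sigma=\rho g_1g$ fixes $h(D)$ pointwise and has its image in $E$. Choose $s\ge1$ such that $\sigma^s\sigma^s=\sigma^s$. The image of $\sigma^s$ is a retract lying between $h(D)$ and $E$, so it equals $E$. Hence $\sigma^s$ is the identity on $E$, and $g'=\sigma^{s-1}\rho g_1$ satisfies (2).
\end{proof}

Fix $E$ and $G$ as in Lemma~\ref{lem:selector}. Let $\cQ$ be an instance of $\CSP((\Gm_E)^*)$ in which no variable is pinned to two different values. We construct an instance $\cP(\cQ)$ of $\CSP(\Gm)$ as follows.
\begin{enumerate}
\item Add new variables $z_a$, $a\in D$. For every $R\in\Gm$ and $(a_1,\dots,a_r)\in R$ add the constraint $R(z_{a_1},\dots,z_{a_r})$.
\item In every constraint of $\cQ$ other than a pinning constraint, replace the relation by a relation of $\Gm$ of which it is the restriction.
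\item Replace every variable pinned to $a\in E$ by $z_a$, and delete the pinning constraints.
\end{enumerate}

\begin{lemma}\label{lem:reduction}
The instance $\cQ$ is unsatisfiable if and only if $G\in\I(\cP(\cQ))$.
\end{lemma}

\begin{proof}
A solution of $\cQ$, together with $z_a\mapsto a$ for all $a\in D$, gives a solution of $\cP(\cQ)$. At this solution $G$ takes the value $G(\id)\ne0$.

Conversely, let $\vf$ be a solution of $\cP(\cQ)$ at which $G$ is nonzero. By step~1 the map $g:a\mapsto\vf(z_a)$ is an endomorphism, and $G(g)\ne0$. Take $g'$ from Lemma~\ref{lem:selector}(2). Then $g'\circ\vf$ is a solution of $\cP(\cQ)$ that takes values in $E$ and sends $z_a$ to $a$ for every $a\in E$. It therefore defines a solution of $\cQ$.
\end{proof}

\begin{proposition}\label{pro:hard}
If $d\ge\tau(\Gm)$, then $\IMP_d(\Gm)$ is \coNP-complete.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:selector} with $\cH=\cT$. Since $h\notin\cT$ and $h(D)\sse E$, the language $\Gm_E$ is not Taylor. By Theorem~\ref{thm:CSP} the problem $\CSP((\Gm_E)^*)$ is \NP-complete. It remains so if we exclude the trivially unsatisfiable instances with a variable pinned to two values. Lemma~\ref{lem:reduction} reduces its complement to $\IMP_d(\Gm)$.
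\end{proof}

\subsection{The largest finite threshold}

\begin{proposition}\label{pro:sharp}
Let $t\ge3$ and let $\Gm=\{\iota\}$, where $\iota\sse D^t$ consists of the tuples whose entries are not all distinct. Then $\tau(\Gm)=\binom t2$.
\end{proposition}

\begin{proof}
The polymorphisms of $\iota$ form the S\l upecki clone: each of them is non-surjective or depends on at most one argument (see \cite{Lau06}). So the idempotent ones are projections, and $\Gm$ is not Taylor. Every map $D\to D$ is an endomorphism. Hence every nonempty proper subset $E\subset D$ is a retract, and $\Gm_E=\{E^t\}$ is Taylor. It follows that $\cT$ is the set of all non-injective maps.

Suppose that $F$ vanishes on $\cT$ and $F(\pi)\ne0$ for a permutation $\pi$. Let $H=\prod_{a<b}(z_a-\pi(b))$, so that $H(\pi)\neq0$. If $\pi'\ne\pi$ is a permutation and $a$ is the least element with $\pi'(a)\ne\pi(a)$, then $\pi'(a)=\pi(b)$ for some $b>a$, and so $H(\pi')=0$. Thus $FH$ is nonzero at exactly one point of $D^D$. By Lemma~\ref{lem:grid}(2) we have $\deg F+\binom t2\ge t(t-1)$, that is, $\deg F\ge\binom t2$. The opposite inequality for $\tau(\Gm)$ is Lemma~\ref{lem:bound}.
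\end{proof}

Lemma~\ref{lem:bound} and Propositions~\ref{pro:easy}, \ref{pro:hard} and~\ref{pro:sharp} together prove Theorem~\ref{thm:dichotomy}.

\section{Local generators and truncated Gr\"obner bases}\label{sec:GB}

We first transfer the representation \eqref{eq:local} from the retracts to $D$. For $h\in\End(\Gm)$, $b\in D$, and a partial assignment $\gamma:S\to D$, put
\begin{equation}\label{eq:pullback}
\delta^h_b=\sum_{a\,:\,h(a)=b}\delta_a,\qquad
\chi^h_\gamma=\prod_{x\in S}\delta^h_{\gamma(x)}(x)=\sum_{\beta\in D^S:\ h\circ\beta=\gamma}\chi_\beta.
\end{equation}
At a point $\vf\in D^X$ the polynomial $\chi^h_\gamma$ equals $1$ if $h\circ\vf$ extends $\gamma$, and $0$ otherwise.

\begin{lemma}\label{lem:certificate}
Let $\cH$ be $\cT$ or $\cB$. For each $h\in\cH$ fix a retract $E_h\supseteq h(D)$ as in the definition of $\cH$. Let $f\in\I(\cP)$ and $\deg f\le d<\theta(\cH)$. Then in time $2^{O(d)}N^{O(1)}$ one can find an identity
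\begin{equation}\label{eq:certificate}
f=\sum_{h\in\cH}\sum_\gamma\nu_{h,\gamma}\,\chi^h_\gamma+\sum_{x\in X}q_xf_D(x),\qquad\nu_{h,\gamma}\in\Q,
\end{equation}
where, for each $h$, the index $\gamma$ runs over non-extendable partial assignments of $\cP_{E_h}$ on at most $2d$ variables. Each monomial of $q_x$, multiplied by $f_D(x)$, has degree at most $2d(t-1)$ and involves at most $2d$ variables.
\end{lemma}

\begin{proof}
For each $h\in\cH$ the language $\Gm_{E_h}$ is Taylor, and $f$ vanishes on $\Sol(\cP_{E_h})$. Proposition~\ref{pro:system}(3), applied at $\psi=h\circ\vf$, gives $f(h\circ\vf)=\sum_\gamma\mu_{h,\gamma}\chi^h_\gamma(\vf)$ for all $\vf\in D^X$. Put $\nu_{h,\gamma}=\lambda_h\mu_{h,\gamma}$, with $\lambda_h$ from Lemma~\ref{lem:average}. Then $f-\sum_{h,\gamma}\nu_{h,\gamma}\chi^h_\gamma$ vanishes on $D^X$.

This difference has $2^{O(d)}N^{O(1)}$ monomials, each of degree at most $2d(t-1)$ and with at most $2d$ variables. Divide each monomial by the domain polynomials of its own variables, as in Lemma~\ref{lem:grid}(1). This takes $2^{O(d)}$ operations per monomial and introduces no new variables. The remainders sum to zero, and the quotients give the $q_x$.
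\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:GB}]
(1) Use \eqref{eq:certificate} with $\cH=\cT$. If $\vf\in\Sol(\cP)$, then $h\circ\vf\in\Sol(\cP_{E_h})$, so $h\circ\vf$ does not extend $\gamma$. Hence every $\chi^h_\gamma$ in \eqref{eq:certificate} belongs to $\I(\cP)$. Expanding the $q_x$ into monomials gives a sum of the required form.

(2) Let $W$ be the space of polynomials in $\I(\cP)$ of degree at most $d$. Let $S_1,\dots,S_m$ list all sets of at most $d$ variables, and regard the coefficients of $f$ as additional unknowns. For each retract $E$ with $\Gm_E$ Taylor, form the system \eqref{eq:sys1}--\eqref{eq:sys2} for $\cP_E$, with its own unknowns $g_{ij}(\alpha)$. Together these form a homogeneous linear system of polynomial size. By Propositions~\ref{pro:system} and~\ref{pro:easy}, the space $W$ is the projection of its solution space onto the coefficients of $f$. So a basis of $W$ can be computed in polynomial time.

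The remaining step is standard, see \cite{FGLM,BR20}. Bring this basis to reduced row echelon form, with the monomials listed in decreasing graded lexicographic order. The order refines the degree, so the pivots are exactly the leading monomials of $\I(\cP)$ of degree at most $d$. The row with pivot $u$ is therefore $u$ minus the normal form of $u$. The elements of degree at most $d$ in the reduced Gr\"obner basis are the rows whose pivot is not divisible by another pivot.

Finally, by the division algorithm, $W$ is spanned by the products $ug$ of degree at most $d$, where $u$ is a monomial and $g$ is one of these rows. A representation of $f\in W$ in terms of them is found by Gaussian elimination.
\end{proof}

Since we compute all of $W$, we also solve the problem $\chi\IMP_d(\Gm)$ of \cite{BR20}, in which the coefficients of $f$ are to be found.

\begin{example}
The number $2d$ in Theorem~\ref{thm:GB}(1) is optimal. Let $D=\{0,1\}$ and let $\cP$ consist of the single constraint $x_1+\dots+x_{2d}\equiv0\pmod2$, which has an affine polymorphism. The ideal contains $f=\prod_{i\le d}(1-2x_i)-\prod_{i>d}(1-2x_i)$. Every assignment to fewer than $2d$ variables is extendable. So every member of $\I(\cP)$ in fewer than $2d$ variables vanishes on all of $D^{2d}$, whereas $f$ does not.
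\end{example}

\section{Polynomial Calculus and SOS proofs}\label{sec:PC}

In this section we prove Theorem~\ref{thm:PC}. Its last two sentences are contained in Lemma~\ref{lem:bound}.

\subsection{Constructing derivations}

It is known that PC simulates local consistency \cite{JJGD13,AO19,BMV25}. Lemma~\ref{lem:certificate} lets us apply this to arbitrary members of the ideal, because it expresses $f$ through partial assignments that local consistency can refute.

\begin{proof}[Proof of Theorem~\ref{thm:PC}(1)]
Take the identity \eqref{eq:certificate} with $\cH=\cB$. Its last sum is derived from the domain polynomials in degree $2d(t-1)$. It remains to derive each $\chi^h_\gamma$. Let $k$ be at least the arity of every relation of $\Gm$, and large enough to witness bounded width for all the languages $(\Gm_{E_h})^*$, $h\in\cB$.

Fix $h$ and $\gamma$, and put $E=E_h$. Let $\cQ$ be $\cP_E$ with the variables in the domain of $\gamma$ pinned according to $\gamma$. Then $\cQ$ is unsatisfiable, so its empty assignment is $k$-refuted. We show by induction on the rules of Section~\ref{sec:width} that for every $k$-refuted assignment $\alpha$ of $\cQ$ the polynomial
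\[
\chi^h_\gamma\,\chi^h_\alpha
\]
has a derivation from $\cP$ of degree at most $(2d+k)(t-1)$. For the empty $\alpha$ this is what we need.

Consider (R1), and suppose first that $\alpha$ violates a constraint of $\cP_E$. Let $\alpha_0$ be the restriction of $\alpha$ to the variables of that constraint. Since $h$ is an endomorphism with image in $E$, every $\beta$ with $h\circ\beta=\alpha_0$ violates the corresponding constraint of $\cP$. By \eqref{eq:pullback}, $\chi^h_{\alpha_0}$ is a sum of axioms, and $\chi^h_\gamma\chi^h_\alpha$ is a multiple of it.

Suppose next that $\alpha$ violates a pinning constraint, so that $\alpha(x)\ne\gamma(x)$ for some $x$. Then $\delta^h_{\gamma(x)}(x)\,\delta^h_{\alpha(x)}(x)$ vanishes on $D$. Hence $\chi^h_\gamma\chi^h_\alpha$ is a multiple of $f_D(x)$.

In the case (R2), $\chi^h_\gamma\chi^h_\alpha$ is a multiple of a polynomial already derived. In the case (R3), we have $\sum_{b\in E}\delta^h_b=\sum_{a\in D}\delta_a=1$. So $\chi^h_\gamma\chi^h_\alpha$ is the sum of the polynomials already derived for the extensions of $\alpha$ to the variable $y$.

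The $k$-refuted assignments, and the rules that produce them, are found in time $N^{O(k)}$. Every polynomial in the derivation of $\chi^h_\gamma$ involves at most $2d+k$ variables, and has $2^{O(d)}$ monomials with coefficients of $O(d+1)$ bits. As there are $2^{O(d)}N^{O(1)}$ pairs $(h,\gamma)$, the time bound follows.
\end{proof}

\subsection{The lower bound}

We turn a derivation of the polynomial $G$ into a refutation by a substitution. For Boolean affine languages an argument of this kind appears in \cite{BM26}.

\begin{proof}[Proof of Theorem~\ref{thm:PC}(2)]
Apply Lemma~\ref{lem:selector} with $\cH=\cB$. Then $\deg G\le\omega(\Gm)\le d$, and $(\Gm_E)^*$ does not have bounded width. Suppose that, for some constant $K$, every member of degree at most $d$ of every ideal $\I(\cP)$ has a derivation of degree at most $K$.

Let $\cQ$ be an unsatisfiable instance of $\CSP((\Gm_E)^*)$. If some variable is pinned to two values, the Boolean encoding of $\cQ$ has a refutation of constant degree. Otherwise $G\in\I(\cP(\cQ))$ by Lemma~\ref{lem:reduction}. Take a derivation of $G$ of degree at most $K$, and substitute
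\[
z_a\mapsto a\quad(a\in D),\qquad x\mapsto\sum_{b\in E}b\,y_{x,b}\quad\text{(for all other variables $x$)}.
\]
The substitution is affine. So we obtain a derivation of degree at most $K$ of the nonzero constant $G(\id)$ from the images of the axioms of $\cP(\cQ)$.

The domain polynomials of the $z_a$, and the axioms of the constraints from step~1 of the construction, are mapped to $0$. Every other axiom comes from one variable or one constraint of $\cQ$. Its image vanishes at all common zeros of the Boolean axioms of that variable or constraint, of the variables involved, and of the constraints pinning them. Indeed, such a zero encodes an assignment with values in $E$ that respects the constraint and the pins. These Boolean axioms include all the relevant $y_{x,b}^2-y_{x,b}$, so the image lies in the ideal they generate and can be derived from them. Up to renaming variables only finitely many such situations occur. Hence these derivations have degree at most a constant $K'$ depending only on $\Gm$.

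Thus all unsatisfiable instances of $\CSP((\Gm_E)^*)$ have refutations of bounded degree, contrary to Theorem~\ref{thm:AO}.
\end{proof}

\subsection{Bit complexity of SOS proofs}

An \emph{SOS proof} of $r\ge0$ from $\cP$ is an identity $r=\sum_is_i^2+\sum_jq_jp_j$ in which the $p_j$ are axioms of $\cP$. Its degree is the largest degree of a summand. Let $n=|X|$ and $d\ge1$. As in \cite{BMV25}, we assume that $r$ has bit size polynomial in $n$.

The PC criterion of \cite{BMV25} states the following. Suppose that the elements of a $2d$-truncated graded lexicographic Gr\"obner basis of $\I(\cP)$ have coefficients bounded by $2^{\mathrm{poly}(n^d)}$, and have PC derivations from $\cP$ of degree $O(d)$ and size $\mathrm{poly}(n^d)$. If $r\ge0$ has an SOS proof of degree $2d$, then for every $\varepsilon>0$ there is an SOS proof of $r+\varepsilon\ge0$ of degree $O(d)$ with coefficients bounded by $2^{\mathrm{poly}(n^d,\log(1/\varepsilon))}$.

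When $\Gm^*$ has bounded width, the two hypotheses are supplied by Theorems~\ref{thm:GB}(2) and~\ref{thm:PC}(1).

\begin{corollary}\label{cor:SOS}
Fix $d\ge1$ and a language $\Gm$ such that $\Gm^*$ has bounded width, and let $\cP$ be an instance of $\CSP(\Gm)$. If $r\ge0$ has an SOS proof from $\cP$ of degree $2d$, then for every $\varepsilon>0$ the inequality $r+\varepsilon\ge0$ has an SOS proof from $\cP$ of degree $O(d)$ with coefficients bounded by $2^{\mathrm{poly}(n^d,\log(1/\varepsilon))}$.
\end{corollary}

\section{Conclusion and future work}

In characteristic zero the complexity of $\IMP_d(\Gm)$, and the existence of bounded degree PC derivations, are now determined for all finite languages and all fixed degrees. Two neighbouring questions remain open.

The first concerns positive characteristic. Theorem~\ref{thm:span} fails over $\mathrm{GF}(2)$: the relation $x+y+z=0$ has full binary projections and satisfies a linear dependency involving all three coordinates. Is $\IMP_d(\Gm)$ nevertheless tractable over every finite field for all Taylor languages?

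The second concerns polynomials of unbounded degree given as lists of monomials. Example~\ref{ex:unbounded} shows that the boundary of tractability is different there. Its hardness proof uses the numerical values of the domain elements, so a classification may have to take these values into account as well as the polymorphisms.

\end{document}
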